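\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\cH{\mathcal H}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{Invariant surfaces of Anosov automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smale and Hirsch asked whether a hyperbolic toral automorphism can leave invariant a closed connected topological manifold other than a torus. We show that it can. Every closed orientable surface of genus $g\ge2$ embeds in $\T^4$ as a locally flat invariant set of an irreducible hyperbolic automorphism. The ambient dimension is the least possible, and the embedding can be made H\"older with any exponent less than one.
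\end{abstract}

\maketitle

\section{Introduction}

Let $\T^n=\R^n/\Z^n$. A matrix $L\in GL(n,\Z)$ with no eigenvalue on the unit circle induces an {\it Anosov automorphism} $L\colon\T^n\to\T^n$. We call $L$ {\it irreducible} if its characteristic polynomial is irreducible over $\Q$. A compact set $K\subset\T^n$ is {\it invariant} if $L(K)=K$. The evident examples of connected invariant manifolds are cosets of subtori. The following question goes back to Smale and Hirsch~\cite{Hi}; see also~\cite{Fa,Ba}.

\begin{question}
Can an invariant set of an Anosov automorphism of $\T^n$ be homeomorphic to a closed connected manifold other than a torus?
\end{question}

Invariant sets never have dimension $n-1$~\cite{Hi}, although there are many of lower dimension~\cite{Ha,Pr}. Franks~\cite{F2} proved that an invariant set which contains a $C^2$ arc also contains a coset of a non-trivial subtorus, invariant under a power of $L$. Ma\~n\'e~\cite{Ma} extended this to rectifiable arcs. So one has to look for examples among fractal sets.

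The first case to consider is that of a surface $S$. The restriction of $L$ is expansive and hence, by the theorem of Hiraide and Lewowicz~\cite{Hr,Le}, it is conjugate to a pseudo-Anosov map. Conversely, suppose that $f\colon S\to S$ is a homeomorphism and $\iota\colon S\to\T^n$ is a continuous map such that $\iota\circ f$ is homotopic to $L\circ\iota$. Franks~\cite{F1} showed that $\iota$ is homotopic to a map $h$ satisfying
$$
h\circ f=L\circ h .
$$
This {\it Franks map} is unique up to translation by a fixed point of $L$. The problem is to decide whether it can be injective.

Fathi~\cite{Fa} showed that, for many pseudo-Anosov maps with orientable foliations, $h$ is locally injective away from the singularities. Band~\cite{Ba} found a class of such maps for which local injectivity always fails at the singularities. Barge and Kwapisz~\cite{BK} proved that $h$ is almost everywhere one-to-one when the foliations are orientable, $f_*$ is hyperbolic on $H_1(S;\R)$ and $L=f_*$. Every pseudo-Anosov map also has a hyperbolic extension due to Fathi, used recently in~\cite{CRRU}, but its phase space is not a torus. As far as we know, no injective Franks map of a surface of higher genus has been found, and the Question has remained open.

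Our approach has a parallel in the work of Farrell and Gogolev~\cite{FG} on the space of Anosov diffeomorphisms. They treat the conjugacy to the linear model as a canonical function of the dynamics. They then obtain topological information from a family of systems on which this function is a known inclusion, namely the inclusion of diffeomorphisms into homeomorphisms. We treat the Franks map in the same way. Let $\Theta\subset\T^2$ be the quotient of the honeycomb graph. There is a surface of genus two made of six squares,
$$
S\hookrightarrow\Theta\times\Theta\hookrightarrow\T^2\times\T^2 ,\eqno(\ast)
$$
and we find a family of pseudo-Anosov maps of $S$ whose Franks maps converge uniformly to the inclusion~$(\ast)$. Being close to an embedding does not make a map injective. However, two points with the same image under $h$ have the same images at all times, so their whole orbits stay close. An expansivity estimate, valid at a scale that is uniform over the family, then forces the two points to coincide.

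\section{Results}

We begin with an explicit answer to the Question. Let $I$ be the $2\times2$ identity matrix, and for integers $a,b$ put
$$
L_{a,b}=\begin{pmatrix} I& aJ\\ -bJ&(1+3ab)I\end{pmatrix},\qquad\text{where}\quad
J=\begin{pmatrix}1&-2\\2&-1\end{pmatrix}.
$$
Since $J^2=-3I$, we have $L_{a,b}^2-(2+3ab)L_{a,b}+1=0$. Hence $L_{a,b}$ is an Anosov automorphism of $\T^4$ when $a,b>0$, and its stable and unstable subspaces are two-dimensional.

\begin{theorem}\label{thm_explicit}
Let $a,b\ge3$. There exist a pseudo-Anosov map $f$ of the closed orientable surface $S$ of genus two and a topological embedding $h\colon S\to\T^4$ such that $h\circ f=L_{a,b}\circ h$. All singularities of $f$ have three prongs, and $h$ is onto on fundamental groups.
\end{theorem}

For instance, the automorphism
$$
L_{3,3}=\begin{pmatrix}1&0&3&-6\\0&1&6&-3\\-3&6&28&0\\-6&3&0&28\end{pmatrix}
$$
has an invariant surface of genus two. The proof is elementary and occupies Appendix~\ref{appA}.

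The same method works in any genus and allows unequal amounts of twisting. By the {\it Jacobian torus} of a closed orientable surface $S$ we mean $H_1(S;\R)/H_1(S;\Z)$.

\begin{prop}\label{prop_general}
Let $k\ge3$ and let $q_i$, $i\in\Z/2k$, be positive integers. On the closed orientable surface $S$ of genus $k-1$ there is a sequence of pseudo-Anosov maps $f_a$, $a\ge1$, such that the following holds for all sufficiently large $a$.
\begin{enumerate}
\item The automorphism $L_a$ of the Jacobian torus induced by $f_a$ is Anosov.
\item There is an embedding $h_a$ of $S$ into the Jacobian torus which induces the identity on $H_1$ and satisfies $h_a\circ f_a=L_a\circ h_a$.
\item The map $f_a$ has four singularities, each with $k$ prongs. Its invariant foliations are orientable if $k$ is even.
\end{enumerate}
Moreover, given $\alpha<1$, the map $h_a$ is $\alpha$-H\"older for all sufficiently large $a$.
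\end{prop}

\begin{prop}\label{prop_irreducible}
If $k=3$ and $(q_0,\dots,q_5)=(1,1,1,2,1,3)$, then every positive power of $L_a$ is irreducible.
\end{prop}

The maps $f_a$ are constructed, and both propositions are proved, in Appendix~\ref{appB}.

Recall that a surface in a $4$-manifold is {\it locally flat} if near each of its points the pair is homeomorphic to $(\R^4,\R^2)$.

\begin{prop}\label{prop_flat}
Let $L$ be an Anosov automorphism of $\T^4$ with two-dimensional stable subspace. Let $f\colon S\to S$ be a pseudo-Anosov map all of whose singularities have three prongs. If $h\colon S\to\T^4$ is an embedding with $h\circ f=L\circ h$, then $h(S)$ is locally flat.
\end{prop}

See Appendix~\ref{appC} for the proof.

\begin{theorem}\label{thm_main}
The following statements hold.
\begin{enumerate}
\item For every $g\ge2$ and $\alpha<1$ there is an Anosov automorphism of $\T^4$, with all positive powers irreducible, that has a locally flat invariant closed orientable surface of genus $g$. This surface is the image of an $\alpha$-H\"older embedding.
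\item For every Anosov automorphism $B$ of $\T^2$, some positive power of $B\times B$ has a locally flat invariant closed orientable surface of genus at least two.
\item For every $g\ge2$ there is a pseudo-Anosov map in genus $g$ whose Franks map to the Jacobian torus $\T^{2g}$ is an embedding. If $g$ is odd, this map can be chosen to have orientable foliations.
\item For every $n\ge4$ there is an Anosov automorphism of $\T^{n+2}$ with a locally flat invariant closed connected $n$-manifold that is not homotopy equivalent to a torus.
\end{enumerate}
\end{theorem}

\begin{remark}
By assertion 3, the Franks map can be injective even under the hypotheses of~\cite{BK}, where injectivity was obtained almost everywhere.
\end{remark}

\begin{proof}
We will use the following observation twice. Let $\Sigma\subset\T^4$ be a locally flat surface of genus two such that $\pi_1(\Sigma)\to\pi_1(\T^4)$ is onto. Then the preimage of $\Sigma$ under a connected covering of $\T^4$ of degree $d$ is connected. So it is a locally flat orientable surface of genus $d+1$.

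To prove assertion 1, apply Proposition~\ref{prop_general} with the data of Proposition~\ref{prop_irreducible} and with $a$ so large that $h_a$ is an $\alpha$-H\"older embedding. The automorphism $L_a$ preserves the intersection form, so its stable subspace has dimension two. By Proposition~\ref{prop_flat}, the surface $\Sigma=h_a(S)$ is locally flat. Identify the Jacobian torus with $\R^4/\Z^4$ and choose a sublattice $\Gamma\subset\Z^4$ of index $g-1$. There are finitely many such sublattices, so $L_a^j\Gamma=\Gamma$ for some $j\ge1$. The preimage of $\Sigma$ in $\R^4/\Gamma$ has genus $g$ and is invariant under $L_a^j$. It is parametrized by a lift of $h_a$, which is again $\alpha$-H\"older. Proposition~\ref{prop_irreducible} gives irreducibility.

For assertion 2, choose an even $j$ such that $B^j\equiv I\pmod 9$ and $t=\operatorname{tr}B^j\ge29$. Then $t=2+9b$ with $b\ge3$. Both $B^j\times B^j$ and $L_{3,b}$ are annihilated by the irreducible polynomial $\lambda^2-t\lambda+1$, so they are conjugate over $\Q$. After clearing denominators we get a covering homomorphism $\pi\colon\T^4\to\T^4$ with
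$$
\pi\circ(B^j\times B^j)=L_{3,b}\circ\pi .
$$
Let $\Sigma$ be the invariant surface of $L_{3,b}$ given by Theorem~\ref{thm_explicit}. It is locally flat by Proposition~\ref{prop_flat}, and $\pi^{-1}(\Sigma)$ is the required surface.

Assertion 3 is Proposition~\ref{prop_general} with $k=g+1$. For assertion 4, take the product of $L_{3,3}$ with an Anosov automorphism of $\T^{n-2}$. It leaves invariant $\Sigma\times\T^{n-2}$, whose fundamental group is not abelian.
\end{proof}

\begin{remarks}$ $
\begin{enumerate}
\item Assertion 1 is sharp in two respects. By~\cite{Hi} there are no invariant surfaces in $\T^3$. By~\cite{Ma} the surfaces of assertion 1 contain no rectifiable arcs, so $\alpha=1$ is impossible.
\item An invariant $2$-sphere would lift to a compact invariant set of a hyperbolic affine map of $\R^n$, and such a set is a point. Thus a closed orientable surface is invariant under some Anosov automorphism of $\T^4$ if and only if it is not the sphere.
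\item For $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ we have $\operatorname{tr}B^4=47=2+9\cdot5$. So the fourth power of $B\times B$ already has an invariant surface of higher genus.
\item By the theorem of Franks and Manning~\cite{F1,Mn}, every Anosov diffeomorphism homotopic to one of our automorphisms is conjugate to it, and therefore has an invariant manifold of the same type.
\item We have not treated non-orientable surfaces or $3$-manifolds. {\it Question:} does every pseudo-Anosov map have a power which lifts, on some finite cover, to a map that embeds in an Anosov automorphism?
\end{enumerate}
\end{remarks}

\appendix

\section{Proof of Theorem~\ref{thm_explicit}}\label{appA}

The map $f$ will be a product of two multitwists, as in Thurston's construction~\cite{Th}. Writing its orbits as solutions of a second order recurrence with a large coefficient is a device familiar from the anti-integrable limit of Aubry and Abramovici~\cite{AA}.

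\subsection{Step 1: the surface}
Let $\omega=e^{2\pi i/3}$ and $\theta=\omega-\omega^2=i\sqrt3$, and let $\Lambda=\theta\,\Z[\omega]\subset\C$. In the basis $\theta,\theta\omega$ of $\Lambda$, multiplication by $\theta$ has matrix $J$. So we can identify $\T^4$ with $(\C/\Lambda)^2$ in such a way that $L=L_{a,b}$ is given by
\begin{equation}\label{eq_L}
L(x,y)=\bigl(x+a\theta y,\;y-b\theta(x+a\theta y)\bigr).
\end{equation}

Let $\cH\subset\C$ be the union of the segments $[v,v+\omega^j]$, where $v\in\Lambda$ and $j\in\Z/3$. We call $j$ the {\it type} of such an edge. The set $\cH$ is the $1$-skeleton of a tiling by regular hexagons of side $1$. Its vertex set is $\Lambda\cup(\Lambda+1)$, and each vertex meets one edge of each type. Disjoint edges of $\cH$ are at distance at least $1$.

The quotient $\Theta=\cH/\Lambda$ is a graph with two vertices, joined by three edges $e_0,e_1,e_2$. Put
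$$
S=\bigcup_{i\ne j}e_i\times e_j\;\subset\;\Theta\times\Theta\;\subset\;\T^4 .
$$
This complex has $4$ vertices, $12$ edges and $6$ squares. The link of each vertex is the complete bipartite graph $K_{3,3}$ with a perfect matching removed, which is a hexagon. Hence $S$ is a closed connected surface with Euler characteristic $-2$. Give $e_j\times e_{j+1}$ the product orientation and $e_{j+1}\times e_j$ the opposite one. These orientations agree along every edge, so $S$ is orientable of genus two. Since $S$ contains $\Theta\times\{0\}$ and $\{0\}\times\Theta$, the inclusion $S\subset\T^4$ is onto on fundamental groups.

Denote by $\widehat S\subset\C^2$ the preimage of $S$. It consists of the pairs $(x,y)\in\cH\times\cH$ such that $x$ and $y$ are not interior points of two edges of the same type.

\subsection{Step 2: the twists}
If the open edges of type $j$ are deleted from $\cH$, what is left is a disjoint union of polygonal lines, which we call {\it $j$-zigzags}. Orient each of them so that its edge vectors are alternately
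\begin{equation}\label{eq_zigzag}
\omega^{j+1}=\tfrac12(\theta-1)\omega^j\qquad\text{and}\qquad-\omega^{j-1}=\tfrac12(\theta+1)\omega^j .
\end{equation}
Let $\sigma_j^s$ be the flow that moves points along the $j$-zigzags at unit speed. It commutes with translations by $\Lambda$. From~\eqref{eq_zigzag} we get $\sigma_j^2(x)=x+\theta\omega^j$ and, for every $s$,
\begin{equation}\label{eq_slide}
\sigma_j^s(x)-x-\tfrac s2\,\theta\omega^j\in\left[-\tfrac12,\tfrac12\right]\cdot\omega^j .
\end{equation}

Let $m\in\Z$ and $(x,y)\in\widehat S$. If $y$ is a vertex, put $\tau_m(x,y)=x+m\theta y$. This point lies in $\cH$ because $\theta y\in\Lambda$. Otherwise $y$ is interior to an edge of some type $j$, and $x$ lies on a $j$-zigzag. In this case write $y=v+t\omega^j$, where $v$ is an endpoint of the edge, and put
\begin{equation}\label{eq_tau}
\tau_m(x,y)=\sigma_j^{2mt}(x)+m\theta v .
\end{equation}
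Because $\sigma_j^2$ is the translation by $\theta\omega^j$, the result is the same for both endpoints $v$, and $\tau_m$ is continuous on $\widehat S$. Define the remainder
$$
r_m(x,y)=\tau_m(x,y)-x-m\theta y .
$$
It is $\Lambda^2$-periodic. By~\eqref{eq_slide},
\begin{equation}\label{eq_rem}
r_m(x,y)\in\left[-\tfrac12,\tfrac12\right]\cdot\omega^j\quad\text{whenever $y$ lies on a closed edge of type $j$.}
\end{equation}

The map $(x,y)\mapsto(\tau_m(x,y),y)$ is a homeomorphism of $\widehat S$; its inverse is obtained by replacing $m$ with $-m$. Since $\widehat S$ is symmetric in $x$ and $y$, we can define
$$
H(x,y)=(\tau_a(x,y),y),\qquad V(x,y)=(x,\tau_{-b}(y,x)),\qquad \hat f=V\circ H .
$$
These maps descend to homeomorphisms of $S$. Let $f\colon S\to S$ be the one induced by $\hat f$.

The six unit squares give $S$ a flat structure with four cone points of angle $3\pi$. Use positively oriented charts whose first axis is parallel to the first factor and whose second axis is parallel to the second; the transition maps have the form $z\mapsto\pm z+c$. In these charts $H$ and $V$ are affine, with derivatives
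$$
\pm\begin{pmatrix}1&-2a\\0&1\end{pmatrix}\qquad\text{and}\qquad\pm\begin{pmatrix}1&0\\-2b&1\end{pmatrix}.
$$
The product has trace $\pm(2+4ab)$. Hence $f$ is pseudo-Anosov~\cite{Th}, and it has a three-pronged singularity at each vertex.

\subsection{Step 3: the Franks map}
Put $m_n=a$ for odd $n$ and $m_n=-b$ for even $n$. Given $p\in\widehat S$, define a sequence $(x_n)_{n\in\Z}$ in $\cH$ by $\hat f^{\,n}(p)=(x_{2n},x_{2n+1})$. Then $(x_{n-1},x_n)\in\widehat S$ for every $n$, and
\begin{equation}\label{eq_orbit}
x_{n+1}=\tau_{m_n}(x_{n-1},x_n)=x_{n-1}+m_n\theta x_n+\rho_n ,
\end{equation}
where $\rho_n=r_{m_n}(x_{n-1},x_n)$. Each $\rho_n$ is a continuous $\Lambda^2$-periodic function of $p$, and $|\rho_n|\le\frac12$. By~\eqref{eq_L}, the orbits of $L$ in $\C^2$ correspond in the same way to the solutions of
\begin{equation}\label{eq_linear}
z_{n+1}=z_{n-1}+m_n\theta z_n .
\end{equation}

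The sequence $z_n=x_n+w_n$ solves~\eqref{eq_linear} if and only if
\begin{equation}\label{eq_w}
w_n=\frac{w_{n+1}-w_{n-1}+\rho_n}{m_n\theta}\qquad\text{for all }n .
\end{equation}
Since $|m_n\theta|\ge3\sqrt3>5$, the right side of~\eqref{eq_w} defines a contraction of the space of bounded sequences. So there is exactly one bounded solution $(w_n)$, and
\begin{equation}\label{eq_close}
\sup_n|w_n|\le\frac1{2(\sqrt3\min(a,b)-2)}<\frac16 .
\end{equation}
Each $w_n$ is a continuous $\Lambda^2$-periodic function of $p$, because it is the uniform limit of the iterates of the contraction.

Define $\hat h(p)=(z_0,z_1)$. Replacing $p$ with $\hat f(p)$ shifts the sequences $(x_n)$ and $(\rho_n)$ by two places. By uniqueness it also shifts $(w_n)$, and so $\hat h\circ\hat f=L\circ\hat h$. Therefore $\hat h$ descends to a continuous map $h\colon S\to\T^4$ with $h\circ f=L\circ h$. This map is homotopic to the inclusion, and hence is onto on fundamental groups. By~\eqref{eq_close}, it tends to the inclusion as $a,b\to\infty$.

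\subsection{Step 4: $h$ is injective}
The next lemma is the expansivity estimate mentioned in the introduction. What matters is that its hypothesis does not involve $m$.

\begin{lemma}\label{lemma_sep}
Let $(x,y),(x',y')\in\widehat S$ and suppose that $|y-y'|<1$. Then for every $m\in\Z$
$$
|m|\,|y-y'|\le|x-x'|+|\tau_m(x,y)-\tau_m(x',y')| .
$$
\end{lemma}

\begin{proof}
Put $\Delta=\bigl(\tau_m(x',y')-x'\bigr)-\bigl(\tau_m(x,y)-x\bigr)$. It is enough to show that $|\Delta|\ge|m|\,|y-y'|$.

Suppose first that $y$ and $y'$ lie on a common closed edge, of type $j$. Then
$$
\Delta=m\theta(y'-y)+r_m(x',y')-r_m(x,y).
$$
The first term is a real multiple of $i\omega^j$. By~\eqref{eq_rem}, the other two are real multiples of $\omega^j$, and so they are orthogonal to the first. Hence $|\Delta|\ge\sqrt3\,|m|\,|y-y'|$.

Otherwise, since $|y-y'|<1$, the points $y$ and $y'$ are interior to two edges with a common vertex $v$. After exchanging the two pairs if necessary, we can write
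$$
y=v+t\omega^j,\qquad y'=v+t'\omega^{j+1},
$$
where $t$ and $t'$ have the same sign. By~\eqref{eq_tau},
$$
\Delta=\bigl(\sigma_{j+1}^{2mt'}(x')-x'\bigr)-\bigl(\sigma_j^{2mt}(x)-x\bigr).
$$
Consider the linear functional $\ell(z)=\operatorname{Re}(\omega^{-j-2}z)$, which has norm one. On the edge vectors $\omega^{j+2}$ and $-\omega^j$ of a $(j+1)$-zigzag it takes the values $1$ and $\frac12$. On the edge vectors $\omega^{j+1}$ and $-\omega^{j+2}$ of a $j$-zigzag it takes the values $-\frac12$ and $-1$. Thus $\ell$ increases along the flow $\sigma_{j+1}$ and decreases along the flow $\sigma_j$, in both cases at rate at least $\frac12$. Since $mt$ and $mt'$ have the same sign, the two contributions to $\ell(\Delta)$ add up, and
$$
|\Delta|\ge|\ell(\Delta)|\ge|m|\,(|t|+|t'|)\ge|m|\,|y-y'| .\qedhere
$$
\end{proof}

Now assume that two points of $S$ have the same image under $h$. Since $\hat h$ commutes with translations by $\Lambda^2$, they have lifts $p,p'\in\widehat S$ such that $\hat h(p)=\hat h(p')$. Let $(x_n)$ and $(x_n')$ be the corresponding sequences. A solution of~\eqref{eq_linear} is determined by $(z_0,z_1)$, so both sequences give rise to the same $(z_n)$. By~\eqref{eq_close},
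$$
D=\sup_n|x_n-x_n'|\le\tfrac13 .
$$
Hence Lemma~\ref{lemma_sep} applies to $(x_{n-1},x_n)$ and $(x_{n-1}',x_n')$ for every $n$. Together with~\eqref{eq_orbit} it yields
$$
3\,|x_n-x_n'|\le|x_{n-1}-x_{n-1}'|+|x_{n+1}-x_{n+1}'|\le2D .
$$
Thus $3D\le2D$, so $D=0$ and $p=p'$. We have shown that $h$ is injective. As $S$ is compact, $h$ is an embedding. This proves Theorem~\ref{thm_explicit}.\qed

\section{Proofs of Propositions~\ref{prop_general} and~\ref{prop_irreducible}}\label{appB}

Throughout this appendix, $C$ denotes constants that depend only on $k$ and the $q_i$.

\begin{proof}[Proof of Proposition~\ref{prop_general}]
We follow the four steps of Appendix~\ref{appA}. The honeycomb is replaced by a weighted diamond graph; compare the harmonic realizations of crystal lattices in~\cite{KS}.

For $\varepsilon\in\{0,1\}$ let $W_\varepsilon\cong\R^k$ be the vector space with basis $e_i$, where $i\in\Z/2k$ and $i\equiv\varepsilon\pmod2$. Let $Z_\varepsilon\subset W_\varepsilon$ be the group of integer vectors whose coordinates add up to zero. The segments $[v,v+e_i]$, $v\in Z_\varepsilon$, form a graph. Its quotient $\Theta_\varepsilon$ by $Z_\varepsilon$ has two vertices and $k$ edges, which we also denote by $e_i$, and $H_1(\Theta_\varepsilon;\Z)=Z_\varepsilon$. Put
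$$
X_\varepsilon=W_\varepsilon\Big/\,\R\sum_i\frac{e_i}{q_i},
$$
and fix a Euclidean norm on this space. Let $u_i\in X_\varepsilon$ be the image of $e_i$, let $\Lambda_\varepsilon$ be the image of $Z_\varepsilon$, and let $\cH_\varepsilon$ be the image of the graph. Then $\Lambda_\varepsilon$ is a lattice. Up to scale, the only linear relation among the $u_i$ of a given parity is $\sum u_i/q_i=0$.

\begin{fact}\label{fact_graph}
The projection to $X_\varepsilon$ is injective on the graph. Hence $\Theta_\varepsilon$ is embedded in the torus $X_\varepsilon/\Lambda_\varepsilon$.
\end{fact}

Suppose that two points of the graph differ by a positive multiple of $\sum e_i/q_i$. Each point has at most one coordinate that is not an integer. Since $k\ge3$, some coordinate of the difference is at least $1$, and all the others are positive. This is impossible, because the sum of the coordinates lies in $[0,1]$ on the graph.

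\begin{fact}\label{fact_P}
The formula $Pu_i=q_i(u_{i+1}-u_{i-1})$ defines linear isomorphisms $P\colon X_0\to X_1$ and $P\colon X_1\to X_0$. They take the vertices of $\cH_\varepsilon$ into $\Lambda_{1-\varepsilon}$.
\end{fact}

The formula respects the relation $\sum u_i/q_i=0$, and the last statement is clear. If $P\sum c_iu_i=0$, then $\sum c_iq_i(e_{i+1}-e_{i-1})$ is a multiple of a positive vector and its coordinates add up to zero. So it vanishes. Hence $c_iq_i$ does not depend on $i$, and $\sum c_iu_i=0$.

Let $S\subset\Theta_0\times\Theta_1$ be the union of the $2k$ rectangles with sides $e_i$ and $e_{i+1}$, and orient each of them by $e_i\wedge e_{i+1}$. The link of each of the four vertices is a cycle of length $2k$. So $S$ is a closed oriented surface with Euler characteristic $4-4k+2k$, that is, of genus $k-1$. It contains copies of $\Theta_0$ and $\Theta_1$, and therefore $H_1(S;\Z)\to\Lambda_0\oplus\Lambda_1$ is onto. Both groups are free of rank $2k-2$, so this map is an isomorphism. Thus $X_0/\Lambda_0\times X_1/\Lambda_1$ is the Jacobian torus of $S$. Let $\widehat S\subset X_0\times X_1$ be the preimage of $S$.

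By the Perron--Frobenius theorem there are positive numbers $l_i$ and $\kappa$ such that
$$
q_i(l_{i-1}+l_{i+1})=\kappa l_i\qquad\text{for all }i .
$$
Assign the length $l_i$ to the edge $e_i$. The {\it $i$-zigzags} are the lifts of the circle $e_{i+1}\cup e_{i-1}$, oriented so that their edge vectors are $u_{i+1}$ and $-u_{i-1}$. Let $\sigma_i^s$ be the flow along them that has unit speed for the assigned lengths. Then $\sigma_i^{\kappa l_i}$ is the translation by $Pu_i$.

Suppose that $(x,y)$ or $(y,x)$ belongs to $\widehat S$. If $y$ is a vertex, put $\tau_m(x,y)=x+mPy$. If $y=v+tu_i$ is interior to an edge with endpoint $v$, then $x$ lies on an $i$-zigzag, and we put
$$
\tau_m(x,y)=\sigma_i^{m\kappa l_it}(x)+mPv .
$$
As before, $\tau_m$ is well defined and continuous. The remainder $\tau_m(x,y)-x-mPy$ is periodic. It is bounded by $C$ for all $m$, because $\sigma_i^s(x)-x-\frac{s}{\kappa l_i}Pu_i$ is periodic in $s$. Define $H$ and $V$ as in Appendix~\ref{appA}, with $b=a$, and let $f_a$ be the homeomorphism of $S$ induced by $V\circ H$. Its action on homology is
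\begin{equation}\label{eq_La}
L_a(x,y)=\bigl(x+aPy,\;y-aP(x+aPy)\bigr).
\end{equation}

\begin{fact}\label{fact_pA}
The map $f_a$ is pseudo-Anosov and has property 3 of the proposition.
\end{fact}

The rectangles define a flat structure with four cone points of angle $k\pi$. In positively oriented charts, $H$ and $V$ have derivatives $\pm\left(\begin{smallmatrix}1&-a\kappa\\0&1\end{smallmatrix}\right)$ and $\pm\left(\begin{smallmatrix}1&0\\-a\kappa&1\end{smallmatrix}\right)$. The product has trace $\pm(2+a^2\kappa^2)$, so $f_a$ is pseudo-Anosov with four $k$-pronged singularities. If $k$ is even, reverse the edges $e_{2j}$ and $e_{2j+1}$ for all odd $j$. The resulting coordinates on the rectangles are all positively oriented and differ by translations. Hence the invariant foliations are orientable.

\begin{fact}\label{fact_sep}
There is $d>0$, independent of $m$, such that
$$
|m|\,|y-y'|\le C\bigl(|x-x'|+|\tau_m(x,y)-\tau_m(x',y')|\bigr)
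$$
whenever $y$ and $y'$ lie in the same graph $\cH_\varepsilon$, $|y-y'|<d$, and the right side is defined.
\end{fact}

By Fact~\ref{fact_graph} and periodicity, there is $d>0$ smaller than the distance between any two disjoint closed cells of $\cH_\varepsilon$. Define $\Delta$ as in the proof of Lemma~\ref{lemma_sep}. There are again two cases.

Suppose that $y=v+tu_i$ and $y'=v+t'u_i$ lie on the same closed edge. The vectors $u_{i+1}$ and $u_{i-1}$ are linearly independent, so there is a linear functional $\ell$ with $\ell(u_{i+1})=l_{i+1}$ and $\ell(u_{i-1})=-l_{i-1}$. It satisfies $\ell(\sigma_i^s(x))=\ell(x)+s$ and $\ell(Pu_i)=\kappa l_i$. Hence $\ell(\Delta)=m\kappa l_i(t'-t)$, which gives the inequality.

Otherwise $y=v+tu_i$ and $y'=v+t'u_{i'}$ are interior to two different edges at a vertex $v$, and $t,t'$ have the same sign. The index sets $\{i'+1,i-1\}$ and $\{i'-1,i+1\}$ are disjoint. The only relation among the $u_j$ has positive coefficients, so there is a functional $\ell$ that is positive on $u_{i'+1}$ and $u_{i-1}$, and negative on $u_{i'-1}$ and $u_{i+1}$. This functional increases along $\sigma_{i'}$ and decreases along $\sigma_i$, at rates bounded away from zero. Hence $|\ell(\Delta)|\ge|m|(|t|+|t'|)/C$. Only finitely many functionals are needed, and Fact~\ref{fact_sep} follows.

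We can now finish the proof. Orbits in $\widehat S$ correspond to sequences $(x_n)$, with $x_n\in\cH_0$ for even $n$ and $x_n\in\cH_1$ for odd $n$, such that
$$
x_{n+1}=\tau_{m_n}(x_{n-1},x_n)=x_{n-1}+m_nPx_n+\rho_n .
$$
Here $m_n=(-1)^{n+1}a$ and $|\rho_n|\le C$. Equation~\eqref{eq_w} becomes
\begin{equation}\label{eq_w2}
w_n=(m_nP)^{-1}(w_{n+1}-w_{n-1}+\rho_n).
\end{equation}
By Fact~\ref{fact_P}, for large $a$ the right side is a contraction with ratio at most $C/a$. Taking all $\rho_n=0$, we see that $L_a$ has no non-zero bounded orbit in $X_0\times X_1$. So $L_a$ is Anosov. As in Step 3, the bounded solution of~\eqref{eq_w2} defines a map $h_a$ that is homotopic to the inclusion and satisfies $h_a\circ f_a=L_a\circ h_a$. Moreover $\sup|w_n|\le C/a$.

If two points have the same image under $h_a$, then suitable lifts of them give sequences with $D=\sup|x_n-x_n'|\le C/a$. For large $a$ we have $D<d$, and Fact~\ref{fact_sep} gives $aD\le2CD$. Hence $D=0$ when $a$ is large, and $h_a$ is an embedding.

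It remains to check the H\"older property. Expand the solution of~\eqref{eq_w2} in a Neumann series. The $j$-th term of the series for $w_0$ or $w_1$ is a linear combination of the $\rho_n$ with $|n|\le j+1$. Its coefficients are constant linear maps whose norms add up to at most $(C/a)^{j+1}$. On the flat surface $S$, the maps $H^{\pm1}$, $V^{\pm1}$ and the remainders of $\tau_{\pm a}$ have Lipschitz constant at most $Ca$. So each of these $\rho_n$ is bounded by $C$ and has Lipschitz constant at most $(Ca)^{j+3}$. Therefore the $\alpha$-H\"older norm of the $j$-th term is at most
$$
C\,(C/a)^{j+1}(Ca)^{\alpha(j+3)} .
$$
For fixed $\alpha<1$ and large $a$ these numbers are summable in $j$. Since the inclusion of $S$ is Lipschitz, $h_a$ is $\alpha$-H\"older.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_irreducible}]
We have $q_i=1$ for even $i$. So for odd $i$
$$
-P^2u_i=q_i(2u_i-u_{i+2}-u_{i-2}).
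$$
The corresponding $3\times3$ matrix kills $\sum e_i/q_i$. Its trace is $2(1+2+3)=12$, and its principal $2\times2$ minors add up to $3(2+3+6)=33$. Hence the eigenvalues of $-P^2$ on $X_1$ are $\mu=6\pm\sqrt3$.

Let $y$ be an eigenvector for $\mu$. By~\eqref{eq_La}, $L_a$ preserves the plane spanned by $(Py,0)$ and $(0,y)$, and acts on it with determinant $1$ and trace $2+a^2\mu$. Thus $L_a$ has four distinct positive eigenvalues, given by
$$
\lambda+\lambda^{-1}=2+a^2\mu .
$$
The field $\Q(\lambda)$ contains $\Q(\sqrt3)$ and a square root of $a^2\mu(a^2\mu+4)$. The norm of this last number from $\Q(\sqrt3)$ to $\Q$ equals
$$
33\,a^4\,(33a^4+48a^2+16).
$$
The factor in parentheses is $1$ modulo $3$. So the norm is divisible by an odd power of $3$ exactly, and is not a square. It follows that $\lambda$ has degree four, and the four eigenvalues are Galois conjugate. For every $j\ge1$ their $j$-th powers are also distinct and Galois conjugate. Hence $L_a^j$ is irreducible.
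\end{proof}

\section{Proof of Proposition~\ref{prop_flat}}\label{appC}

We use one classical fact from plane topology: every topologically embedded finite graph in $\R^2$ is carried to a polygonal one by a homeomorphism of $\R^2$; see~\cite[Chapter~10]{Mo}. In particular, an arc can be straightened near an interior point. Likewise a tripod can be straightened near its center, with its three legs going to the rays $\R_+\omega^j\subset\C$ in any prescribed order.

Fix $p\in S$ and lift $h$, on a small neighborhood of $p$, to a map
$$
(h^u,h^s)\quad\text{with values in}\quad E^u\oplus E^s=\R^4 ,
$$
where $E^u$ and $E^s$ are the unstable and stable planes of $L$. The forward iterates of a stable arc of $f$ shrink to points. Hence the difference of the values of the lift at the ends of such an arc tends to zero under forward iteration of $L$, and so it lies in $E^s$. That is, $h^u$ is constant on local stable leaves. In the same way, $h^s$ is constant on local unstable leaves.

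Let $I^u$ and $I^s$ be small neighborhoods of $p$ in its unstable and stable leaves. They are arcs if $p$ is a regular point and tripods if $p$ is singular. Since $h$ is injective and $h^s$ is constant on $I^u$, the map $h^u$ embeds $I^u$ into the plane $E^u$. Similarly $h^s$ embeds $I^s$ into $E^s$. Also, because $h$ is an embedding of a compact space, a sufficiently small neighborhood of $h(p)$ meets $h(S)$ only in the image of a given neighborhood of $p$.

If $p$ is regular, it has a product neighborhood $I^u\times I^s$, and the image of this neighborhood is $h^u(I^u)\times h^s(I^s)$. Straightening the two arcs shows that $h(S)$ is locally flat at $h(p)$.

If $p$ is singular, it has a neighborhood made of six rectangles, each of which is the product of an unstable prong and an adjacent stable prong. Every unstable prong is adjacent to all the stable prongs but one. Label the prongs $I^u_j$ and $I^s_j$, $j\in\Z/3$, so that $I^u_j$ and $I^s_j$ are not adjacent. Straighten the two tripods so that $h^u(I^u_j)$ and $h^s(I^s_j)$ both go to the ray $\R_+\omega^j$. Near $h(p)$, this carries $h(S)$ to the cone
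$$
K=\bigcup_{i\ne j}\R_+\omega^i\times\R_+\omega^j\subset\C^2 .
$$
The linear map $(x,y)\mapsto x-y$ takes the six faces of $K$ homeomorphically onto the six sectors of angle $\pi/3$ spanned by $\omega^i$ and $-\omega^j$, $i\neq j$, and these sectors tile $\C$. So in the coordinates $(x-y,\,x+y)$ the cone $K$ is the graph of a continuous function $\C\to\C$. Such a graph is flat, and the proof is complete.\qed

\begin{thebibliography}{CRRU}

\bibitem[AA]{AA} S. Aubry, G. Abramovici, {\it Chaotic trajectories in the standard map. The concept of anti-integrability.} Phys. D 43 (1990), 199--219.

\bibitem[Ba]{Ba} G. Band, {\it Identifying points of a pseudo-Anosov homeomorphism.} Fund. Math. 180 (2003), 185--198.

\bibitem[BK]{BK} M. Barge, J. Kwapisz, {\it Hyperbolic pseudo-Anosov maps almost everywhere embed into a toral automorphism.} Ergodic Theory Dynam. Systems 30 (2010), 961--972.

\bibitem[CRRU]{CRRU} P. D. Carrasco, F. Rodriguez Hertz, J. Rodriguez Hertz, R. Ures, {\it Entropy and periodic points in pseudo-Anosov isotopy classes.} arXiv:2610.26230.

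\bibitem[FG]{FG} F. T. Farrell, A. Gogolev, {\it The space of Anosov diffeomorphisms.} J. London Math. Soc. (2) 89 (2014), 383--396.

\bibitem[Fa]{Fa} A. Fathi, {\it Some compact invariant sets for hyperbolic linear automorphisms of torii.} Ergodic Theory Dynam. Systems 8 (1988), 191--204.

\bibitem[F1]{F1} J. Franks, {\it Anosov diffeomorphisms.} Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

\bibitem[F2]{F2} J. Franks, {\it Invariant sets of hyperbolic toral automorphisms.} Amer. J. Math. 99 (1977), 1089--1095.

\bibitem[Ha]{Ha} S. G. Hancock, {\it Construction of invariant sets for Anosov diffeomorphisms.} J. London Math. Soc. (2) 18 (1978), 339--348.

\bibitem[Hr]{Hr} K. Hiraide, {\it Expansive homeomorphisms of compact surfaces are pseudo-Anosov.} Osaka J. Math. 27 (1990), 117--162.

\bibitem[Hi]{Hi} M. W. Hirsch, {\it On invariant subsets of hyperbolic sets.} Essays on Topology and Related Topics, Springer, 1970, 126--135.

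\bibitem[KS]{KS} M. Kotani, T. Sunada, {\it Standard realizations of crystal lattices via harmonic maps.} Trans. Amer. Math. Soc. 353 (2001), 1--20.

\bibitem[Le]{Le} J. Lewowicz, {\it Expansive homeomorphisms of surfaces.} Bol. Soc. Brasil. Mat. 20 (1989), 113--133.

\bibitem[Ma]{Ma} R. Ma\~n\'e, {\it Invariant sets of Anosov's diffeomorphisms.} Invent. Math. 46 (1978), 147--152.

\bibitem[Mn]{Mn} A. Manning, {\it There are no new Anosov diffeomorphisms on tori.} Amer. J. Math. 96 (1974), 422--429.

\bibitem[Mo]{Mo} E. E. Moise, {\it Geometric topology in dimensions 2 and 3.} Graduate Texts in Mathematics 47, Springer, 1977.

\bibitem[Pr]{Pr} F. Przytycki, {\it Construction of invariant sets for Anosov diffeomorphisms and hyperbolic attractors.} Studia Math. 68 (1980), 199--213.

\bibitem[Th]{Th} W. P. Thurston, {\it On the geometry and dynamics of diffeomorphisms of surfaces.} Bull. Amer. Math. Soc. 19 (1988), 417--431.

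\end{thebibliography}

\end{document}
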